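# Exponential mixing, diffusion and superdiffusion for the periodic Lorentz gas in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the periodic Lorentz gas in $\mathbb R^d$, $d\ge2$, with disjoint spherical scatterers, or more generally algebraic dispersing ones. We prove that the collision map mixes exponentially, with no assumption on the horizon and no complexity hypothesis. If there is no free slab, the particle converges to a nondegenerate Brownian motion. If there is one, it converges to Brownian motion on the scale $\sqrt{t\log t}$, with the covariance predicted by Dettmann. We also approximate the displacement almost surely by a random walk. This extends the generalized law of the iterated logarithm of Bálint and Terhesiu to every dimension.

## 1. Introduction

### 1.1. The model

Let $d\ge2$ and $D=d-1$. The *scatterers* are pairwise disjoint compact convex bodies in $\mathbb R^d$, with smooth boundaries and positive definite second fundamental form $\mathrm{II}$. The family of scatterers is invariant under a lattice $\mathcal L$ and finite modulo $\mathcal L$. A point moves at unit speed outside them and reflects elastically. Its position at time $t$ is $q(t)$.

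The collision space $M$ consists of the pairs $(q,v)$, where $q$ is a boundary point modulo $\mathcal L$ and $v$ is an outgoing unit vector. Write $v=p+\psi\,\mathsf n(q)$, where $p$ is tangential and $\mathsf n$ is the outer normal. Small $\psi$ means a grazing collision. The collision map $T$ preserves the probability measure $d\mu=\mathrm{const}\cdot dq\,dp$.

We write $O_j,q_j,v_j,p_j,\psi_j$ for the scatterer and the coordinates of the $j$th collision. Put $\tau_j=|q_{j+1}-q_j|$ and $\bar\tau=\int\tau_0\,d\mu$. The *itinerary* is the stationary process $X_j=(O_j,O_{j+1})\bmod\mathcal L$. Let $\kappa_j$ be the vector from the centre of mass of $O_j$ to that of $O_{j+1}$. Then $q_n-q_0=\sum_{j<n}\kappa_j+O(1)$.

We use one qualitative fact about the dynamics.

**(M)** *$T$ is mixing, and remains so when $\mathcal L$ is replaced by a sublattice of finite index.*

Dispersing billiards on a torus with algebraic scatterer boundaries are K-mixing. This is the theorem of Sinai and Chernov [SC], in the form established by Bálint, Chernov, Szász and Tóth [BCST]; see also [Sz]. **So (M) holds, and all our theorems are unconditional, for balls, ellipsoids and all other algebraic scatterers.** For other smooth scatterers we assume (M).

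### 1.2. Previous results

In the plane, diffusion with finite horizon is due to Bunimovich and Sinai [BS]. Exponential mixing is due to Young [Yo] and Chernov [Ch]. Superdiffusion with infinite horizon was predicted by Bleher [Bl] and proved by Szász and Varjú [SV] and by Chernov and Dolgopyat [CD]. Bálint and Terhesiu [BTe] proved a generalized law of the iterated logarithm.

For $d\ge3$, the best result is that of Bálint and Tóth [BT1]. It gives exponential mixing and the central limit theorem under two assumptions: finite horizon, and a bound on the complexity of the singularity set. The second assumption can fail [BT2], and no configuration is known to satisfy it [Ex].

With infinite horizon and $d\ge3$, neither a mixing rate nor a limit law was known. This case includes every lattice arrangement of disjoint balls. Following simulations of Sanders [Sa], Dettmann [De] predicted when superdiffusion occurs and with what covariance. Nándori, Szász and Varjú [NSV] proved his geometric conjectures on the length of one free flight. Marklof and Tóth [MT] proved superdiffusion after first taking the Boltzmann–Grad limit.

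### 1.3. New results

Let $\beta(n)$ be the total variation distance between the joint law of $(X_j)_{j<0}$ and $(X_j)_{j\ge n}$ and the product of their laws.

**Theorem A.** *Assume (M). There are $C>0$ and $\theta<1$ such that $\beta(n)\le C\theta^n$. Hölder functions on $M$ have exponential decay of correlations.*

Let $k$ be a primitive vector of the dual lattice $\mathcal L^*$, taken up to sign. The map $z\mapsto k\cdot z$ sends the scatterers to finitely many arcs of $\mathbb R/\mathbb Z$. Each complementary open arc defines a *free slab* $H$. We put $k_H=k$ and denote the width of the slab by $w_H$, so the arc has length $|k_H|w_H$. There are finitely many free slabs. With $\varphi$ the volume fraction of the scatterers, set
$$\Sigma=\frac{|B^{d-1}|}{|S^{d-1}|(1-\varphi)}\sum_H|k_H|\,w_H^2\Big(I-\frac{k_H\otimes k_H}{|k_H|^2}\Big).\tag{1}$$
Here $B^{d-1}$ is the unit ball of $\mathbb R^{d-1}$ and $S^{d-1}$ is the unit sphere of $\mathbb R^d$. This is Dettmann's matrix.

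**Theorem B.** *Assume (M), and let the initial position and velocity have any absolutely continuous law.*

1. *If there is no free slab, then $(q(nt)/\sqrt n)_{t\in[0,1]}$ converges in law in $C[0,1]$ to a nondegenerate Brownian motion.*
2. *If there is a free slab, then $(q(nt)/\sqrt{n\log n})_{t\in[0,1]}$ converges in law to Brownian motion with covariance $\Sigma$.*

Part 1 covers finite horizon, for instance Eslami's explicit configuration [Es], as well as cylindrical and incipient horizons. For balls of radius $a<1/2$ centred on $\mathbb Z^3$, part 2 holds with
$$\Sigma=\frac{I}{6(1-4\pi a^3/3)}\sum_{\pm k\text{ primitive}}\frac{(1-2a|k|)_+^2}{|k|}.$$

**Theorem C.** *Assume (M). If there is no free slab, $q_n$ satisfies the almost sure invariance principle with error $O(n^{1/2-c})$ for some $c>0$.*

*If there is a free slab, then on an extension of $(M,\mu)$ there are independent copies $Y_j$ of $\kappa_0$ such that, almost surely,*
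$$q_n=\sum_{j<n}Y_j+O\big(\sqrt n\,(\log\log n)^2\big).$$
*In this case $\limsup|q_n|/c_n=1$ almost surely, where*
$$c_n^2=2\bar\tau\|\Sigma\|\,n\log n\,\log\log n\,\big(1+\log\log n\cdot\sin^2\log\log\log n\big).$$

### 1.4. Method

We count itineraries with the inverse unstable Jacobian as weight. A grazing collision then carries a factor $\psi$, so itineraries with many grazing collisions have small total weight.

Each of the remaining itineraries extends to a branch of fixed size, provided trajectories may cut slightly through scatterers that they originally missed. The main observation is that *these extended branches are still disjoint* (Lemma 5). Their total weight is therefore bounded by a volume. This replaces the complexity hypothesis.

We use several known ideas:

- Jacobian-weighted counting, as in [Ts, BD];
- splitting words into prefix, core and suffix, as in [CT];
- standard pairs, as in [CD];
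- the comparison of matched and unmatched pieces, as in [DL];
- the link between long flights and resonances, as in [BGW].

Constants $C,c,A>0$ and $\theta\in(0,1)$ depend only on the configuration and may change from line to line.

## 2. Geometry

### 2.1. Long flights

All flights have length at least $c$. There is $c_0\in(0,1)$ such that every boundary point is touched by an inscribed ball of radius $c_0$. This gives:

**(G)** A line meeting a scatterer with parameter $\psi$ passes through a point of depth at least $c_0\psi^2/2$, at distance $c_0\psi$ from the point of intersection.

We use Khinchin's *flatness theorem* [KL]. If the interior of a convex body $E\subset\mathbb R^m$ misses a translate of a lattice, then some nonzero dual vector $k$ satisfies $\max_Ek\cdot z-\min_Ek\cdot z\le C_m$.

**Lemma 1.** *There is a finite set $\mathcal K$ of primitive dual vectors such that every free segment of length $t$ and direction $v$ has $|k\cdot v|\le C/t$ for some $k\in\mathcal K$. Moreover $\tau_j\le C\psi_j^{-2d}$.*

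*Proof.* For the first claim, apply the flatness theorem to the $c_0$-neighbourhood of the segment. It gives $t|k\cdot v|+2c_0|k|\le C$.

For the second, assume $\tau_j\ge1$. By pigeonhole, some integer $1\le s\le\tau_j$ has $\operatorname{dist}(sv_j,\mathcal L)\le C\tau_j^{-1/d}$. The point $q_j+(s-c_0\psi_j)v_j$ lies on the flight, so (G) gives $\psi_j^2\le C\tau_j^{-1/d}$. ∎

### 2.2. Chains

A *word* of length $n$ is a sequence $w=(O_0,\dots,O_n)$ modulo $\mathcal L$. A *chain* with word $w$ is a polygon with vertices $q_j\in\partial O_j$ that obeys the reflection law. Its $j$th side must leave $O_j$ and reach $O_{j+1}$ transversally and from outside, but **it may cut through other scatterers**. If no side meets another scatterer, the chain is an *orbit*.

We let $v_n$ be the reflection of $v_{n-1}$. A chain is determined by its word and by $(q_0,v_0)$.

For two chains with the same word, let $\Delta$ denote differences. Put $\mathsf m_j^+=\Delta q_j\cdot\Delta v_j$ and $\mathsf m_j^-=\Delta q_j\cdot\Delta v_{j-1}$. We have $v_j-v_{j-1}=2\psi_j\mathsf n(q_j)$, and $(q-q')\cdot\mathsf n(q)\ge c|q-q'|^2$ on each scatterer. Hence
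$$\mathsf m_{j+1}^--\mathsf m_j^+=\tfrac12(\tau_j+\tau_j')|\Delta v_j|^2,\qquad \mathsf m_j^+-\mathsf m_j^-\ge c(\psi_j+\psi_j')|\Delta q_j|^2.\tag{2}$$
In particular, if $\mathsf m_0^+\ge0$ and $q_n=q_n'$, the two chains coincide.

Now take an infinitesimal variation through chains, with displacement $\xi_j$ at $q_j$. Let $y(t)$ be the length of the transverse displacement at arc length $t$, and let $y_j$ be its value at $q_j$. Then $\psi_j|\xi_j|\le y_j\le|\xi_j|$.

The function $y$ is convex, and at $q_j$ the product $yy'$ jumps by $2\psi_j\mathrm{II}(\xi_j)\ge c\psi_jy_j^2$. So if $y'(0+)\ge0$, then $y_{j+1}\ge(1+c\psi_j)y_j$ for $0<j<n$. Put
$$\pi_{ij}=\exp\Big(-\lambda\sum_{i<l<j}\psi_l\Big),$$
with $\lambda\in(0,1)$ a small constant. Using time reversal as well, we get
$$y'(0+)\ge0\ \Rightarrow\ y_j\le\pi_{jn}^2\,y_n,\qquad\quad y_n=0\ \Rightarrow\ y_j\le\pi_{0j}^2\,y_0.\tag{3}$$

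### 2.3. Atoms

Partition each scatterer boundary into finitely many curved cubes, by radial projection of the faces of a cube. Each is the image of $[0,1]^D$ under a smooth chart defined on $[-1,2]^D$. We regard $p$ as a covector, so $\mu$ is a constant multiple of $dq\,dp$ in each chart. For a cube $Q$, let $2Q$ be its closed concentric double.

An *atom of size $r$*, or *$r$-atom*, consists of a dyadic cube $Q$ of side $r\le1/2$ in a chart and a smooth function $S$ on $2Q$. We require that the velocity field $v(q)$ given by $p=dS(q)$ satisfies, on $2Q$,
$$\psi\ge r,\qquad\|\nabla S\|_{C^2}\le1/r,\qquad(q-q')\cdot(v(q)-v(q'))\ge r|q-q'|^2.$$
The last scalar product is taken in $\mathbb R^d$.

We identify the atom with the probability measure $\nu$ on $M$ obtained by lifting normalized Lebesgue measure on $Q$ to the graph of $dS$. The restriction of an atom to a dyadic subcube is an atom. By (2), a chain starting on this graph over $2Q$ is determined by its word and its endpoint.

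In each chart, consider the *leaves* $p=z+\Lambda q$, for $z\in\mathbb R^D$. If the constant $\Lambda$ is large, their generating functions have Riemannian Hessian at least $1$. Second derivatives of $v$ along a leaf are $O(\psi^{-3})$. Hence the leaf through $x$ is an $r$-atom over the dyadic cube of side $r$ containing $x$, whenever $r\le c\psi(x)^4$.

Take maximal such cubes on each leaf. Since $\mu(\psi<s)\le Cs^2$, Fubini's theorem gives:

**(D)** $\mu$ is a mixture of atoms, in which the atoms of size less than $s$ have total weight at most $C\sqrt s$.

### 2.4. Jacobians

Chains from an atom to a fixed endpoint $q_n$ are critical points of
$$\mathcal A=S(q_0)+\sum_{j<n}|q_{j+1}-q_j|.$$
The critical value $S_n(q_n)$ satisfies $dS_n=p_n$. Put $\omega_0=r$ and $\omega_j=\psi_j$ for $j\ge1$. The second variation of $\mathcal A$ is
$$(\operatorname{Hess}S+\psi_0\mathrm{II})(\xi_0)+\sum_{j<n}\frac{|(\xi_{j+1}-\xi_j)^\perp|^2}{\tau_j}+2\!\!\sum_{0<j<n}\!\!\psi_j\mathrm{II}(\xi_j)+\psi_n\mathrm{II}(\xi_n)\ \ge\ c\sum_j\omega_j|\xi_j|^2,\tag{4}$$
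where $\perp$ denotes projection onto $v_j^\perp$. The first term is at least $r|\xi_0|^2$ by the definition of an atom.

Let $H$ be the restriction of this form to $\xi_n=0$, and $H^\circ$ its restriction to $\xi_0=\xi_n=0$. The form is block tridiagonal. Its off-diagonal blocks have determinants $\pm\psi_j\psi_{j+1}\tau_j^{-D}$. With $\Pi=\prod_{j<n}\psi_j\psi_{j+1}\tau_j^{-D}$, block elimination gives Hill's formulas, in orthonormal frames:
$$\Big|\det\frac{\partial q_0}{\partial q_n}\Big|_{S\text{ fixed}}=\frac{\Pi}{\det H},\qquad \rho_{0n}:=\Big|\det\frac{\partial p_0}{\partial q_n}\Big|_{q_0\text{ fixed}}=\frac{\Pi}{\det H^\circ}.\tag{5}$$

On the orbits with a given word, $d\mu=\mathrm{const}\cdot\rho_{0n}\,dq_0\,dq_n$. Under an atom $\nu$, their endpoint has density $f_n=r^{-D}|\det\partial q_0/\partial q_n|$, computed in charts. We write $\rho_{mn}$ for the weight of the subchain from $m$ to $n$.

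By (4), the Schur complement at an index $m$ is at least $c\,\omega_m$. At index $0$ it is at most $C/r$. Therefore, for $0<m<n$,
$$\rho_{0n}\le C\psi_m^{-D}\rho_{0m}\rho_{mn},\qquad f_n\le C\psi_m^{-D}f_m\rho_{mn},\qquad c\rho_{0n}\le f_n\le Cr^{-2D}\rho_{0n}.\tag{6}$$

### 2.5. Shadowing

For an orbit of length $n$ starting on an atom, put
$$R^+=\sum_{j=0}^n\omega_j^{-4}\pi_{0j},\qquad R^-=\sum_{j=0}^n\omega_j^{-4}\pi_{jn}.$$
The *clearance* of the $j$th flight is its distance from the scatterers other than $O_j$ and $O_{j+1}$. Let $\tilde\omega_j$ be the minimum of $\omega_j$ and the clearances of the flights of this orbit adjacent to $q_j$. For $j=0$, include $\operatorname{dist}(q_0,\partial Q)$ in the minimum. Define $\tilde R^\pm$ as above, with $\tilde\omega_j$ in place of $\omega_j$.

**Lemma 2.** *Let $(Q,S)$ and $(Q,S')$ be $r$-atoms with $\|\nabla S-\nabla S'\|_{C^1(2Q)}\le\varepsilon$. Let $x$ be an orbit of length $n\ge1$ starting on the first atom. Suppose that*
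$$E:=\varepsilon r^{-1}R^++\delta R^-$$
*is smaller than a suitable constant. Put $e_j=\varepsilon r^{-1}\pi_{0j}+\delta\pi_{jn}$.*

*Then every $q'\in\partial O_n$ within $\delta$ of $q_n$ is the endpoint of a chain $x'$ with the same word, starting on the graph of $dS'$ over $2Q$. Moreover:*

1. *$|q_j'-q_j|\le Ce_j/\psi_j$, $\ \sum_j|\psi_j'-\psi_j|/\psi_j\le CE$, and $|\log(f_n'/f_n)|\le CE$.*
2. *On this $\delta$-ball, $\|\nabla S_n'\|_{C^2}+|\nabla\log f_n'|\le CR^-$ and $\|\nabla S_n'-\nabla S_n\|_{C^1}\le C\varepsilon r^{-1}\pi_{0n}R^-$.*
3. *If the hypothesis holds with $\tilde R^\pm$, then $x'$ is an orbit starting in $Q$, and $\tilde R^-(x')\le C\tilde R^-(x)$.*

*Proof.* Move $(S,q_n)$ to $(S',q')$ along a path $(S_t,q_n(t))$, $0\le t\le1$. Take $S_t$ to be a convex combination of $S$ and $S'$, with $\|\nabla\dot S_t\|_{C^1}\le C\varepsilon$ and $|\dot q_n|\le C\delta$. Since $\psi$ is concave in $p$, we still have $\psi\ge r$ and $\operatorname{Hess}S_t+\psi\,\mathrm{II}\ge r$. By (4) and the implicit function theorem, the chain continues as long as $\psi_j(t)\ge\psi_j/2$ for all $j$ and $q_0(t)$ stays inside $2Q$.

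Its velocity is a sum of two variations. The first has $S$ fixed and $\xi_n=\dot q_n$, so $y'(0+)\ge0$. The second has $\xi_n=0$ and $H\xi=(-\nabla\dot S_t,0,\dots,0)$, so $|\xi_0|\le C\varepsilon/r$ by (4). Thus (3) gives
$$|\dot q_j|\le Ce_j/\psi_j.$$

Below we use that $e_{j\pm1}\asymp e_j$. We also bound any product of negative powers of neighbouring $\omega$'s, of total degree at most four, by the sum of their inverse fourth powers.

Each $\psi_j$ is a uniformly Lipschitz function of $q_j$ and one neighbouring vertex. Hence $\sum_j|\dot\psi_j|/\psi_j\le CE$. Also $|\dot q_0|\le CEr$. For small $E$, the continuation therefore reaches $t=1$. By (2), the resulting chain does not depend on the path.

Let $\hat H$ be the Hessian of $\mathcal A$ in all variables, in fixed charts. Derivatives of $|q_{j+1}-q_j|$ of orders one to three are uniformly bounded, because $\tau_j\ge c$. So the nonzero blocks in row $j$ of $d\hat H/dt$ are bounded by $C\sum_{|l-j|\le1}\omega_l^{-2}e_l$. By (4), $|(H^{-1})_{ij}|\le C(\omega_i\omega_j)^{-1/2}$. Differentiating (5), with $\frac d{dt}\log\det H=\operatorname{tr}(H^{-1}\dot H)$, gives
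$$\Big|\frac d{dt}\log f_n\Big|\le CE.$$

Next, $\nabla^2S_n(\eta_n)$ is the minimum of $\hat H(\eta)$ over $\eta_0,\dots,\eta_{n-1}$. By (3), the minimizer satisfies $|\eta_j|\le C\pi_{jn}|\eta_n|/\omega_j$. Thus
$$\Big|\frac d{dt}\nabla^2S_n\Big|\le C\sum_j\omega_j^{-4}e_j\pi_{jn}^2.$$
The same bound holds for $|\dot p_n|\le C(|\dot q_{n-1}|+|\dot q_n|)$. Also $|\nabla^2S_n|\le C$, since the Schur complement of (4) at index $n$ lies between zero and the last diagonal block.

Part 2 follows by varying the endpoint and $S$ separately, and using $\pi_{0j}\pi_{jn}\le C\pi_{0n}$. In part 3, each $q_j$ moves by less than $\tilde\omega_j/2$. So the clearances and the distance to $\partial Q$ are at worst halved. ∎

## 3. The growth lemma

For a function $u\ge1$ on $(0,1]$, define
$$Z_n[u]=\sum_w\ \sup_x\ \rho_{0n}(x)\prod_{j=0}^nu(\psi_j).$$
The sum is over words of length $n\ge1$, and the supremum is over orbits with that word.

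### 3.1. A priori bounds

**Lemma 3.** *There is $C_0\ge e$ such that $Z_n[\psi^{-7/8}]\le C_0^n$ for all $n\ge1$.*

*Proof.* Consider the wave front emitted by the point $q_0$. Let $B_j$ be its curvature operator just after collision $j$, so that its quadratic form is $yy'$. Then
$$\rho_{0n}=\psi_0\psi_n\tau_0^{-D}\prod_{0<j<n}\det(I+\tau_jB_j)^{-1}.$$
The jump $2\psi_j\mathrm{II}(\xi_j)$, with $\xi_j$ parallel to $p_j$, shows that $B_j$ has an eigenvalue at least $c/\psi_j$.

Fix integers $k_j\ge0$ and restrict to orbits with $2^{-k_j-1}<\psi_j\le2^{-k_j}$. Put $t_j=\operatorname{dist}(O_j,O_{j+1})\asymp\tau_j$. Define $\vartheta_0=1$ and
$$\vartheta_j=\min_{0\le i<j}\Big[\sum_{l=i+1}^j2^{-k_l}+\frac1{t_i+\dots+t_{j-1}}\Big]\le C.$$
This number depends only on the labels $k_l$ and on $O_0,\dots,O_j$. It has two properties.

*(a) These data determine $v_j$ up to an error $C\vartheta_j$.* Take the minimizing $i$. All of $v_i,\dots,v_{j-1}$ are within $2\vartheta_j$ of $v_j$. Hence $q_j-q_i=s(v_j+O(\vartheta_j))$, where $s=\tau_i+\dots+\tau_{j-1}\ge1/\vartheta_j$. The data determine $q_j-q_i$ up to $O(1)$, which proves (a).

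*(b) $B_j\ge c\vartheta_j$ for $j\ge1$.* Take a variation with $y_0=0$ and $y_j=1$. Let $i<j$ be the last index with $y_i\le1/2$. By convexity, the value of $y'$ just after $q_j$ is at least $1/(2(\tau_i+\dots+\tau_{j-1}))$. By summing the jumps, it is also at least $c\sum_{l=i+1}^j\psi_l$. This proves (b).

It follows that
$$\rho_{0n}\prod_j\psi_j^{-7/8}\le C^n\prod_{j=0}^n2^{-k_j/8}\prod_{j<n}\frac1{t_j(1+t_j\vartheta_j)^{D-1}}.$$

Given $O_0,\dots,O_j$, count the possible $O_{j+1}$ with $t_j\in[t,2t]$. By (a), they lie in a cylinder of length $Ct$ and radius $C(1+t\vartheta_j)$. By Lemma 1, they also lie in a bounded number of slabs of bounded width. By volume, there are at most $Ct(1+t\vartheta_j)^{D-1}$ of them.

By Lemma 1 again, at most $C(1+k_j)$ dyadic values of $t$ occur. Sum successively over $O_n,\dots,O_1$, and then over the labels. The result follows from $\sum_k(1+k)2^{-k/8}<\infty$. ∎

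Put $P=\max\{0,\limsup n^{-1}\log Z_n[1]\}$, which is finite, and let $C_1=2\log C_0$.

**Lemma 4.** *Let $0\le a\le1/4$ and $\eta>0$. There is $\psi_*\in(0,1)$ such that the function*
$$u(\psi)=\psi^{-a}\ \ (\psi\ge\psi_*),\qquad u(\psi)=\psi^{-3/4}\ \ (\psi<\psi_*)$$
*satisfies $Z_n[u]\le C_{a,\eta}\,e^{(P+C_1a+\eta)n}$ for all $n$.*

*Proof.* Fix $m\ge16D$. For each orbit, some residue class modulo $m$ satisfies
$$\prod_{j\text{ in the class}}\psi_j^{-D}\le\prod_j\psi_j^{-D/m}.$$
Cut the orbit at the indices in that class, using (6). Bound the two end blocks by Lemma 3. This gives
$$Z_n[u]\le C_m\max\{1,\,CZ_m[u\psi^{-D/m}]\}^{n/m}.$$

Separate the orbits that have some $\psi_j<\psi_*$, and apply Hölder's inequality to the others:
$$Z_m[u\psi^{-D/m}]\le Z_m[\psi^{-a-D/m}]+\psi_*^{1/16}C_0^m\le\max\{1,Z_m[1]\}\,C_0^{2am+2D}+\psi_*^{1/16}C_0^m.$$
Choose $m$ large, and then choose $\psi_*$ so that the last term is at most $1$. ∎

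### 3.2. The weighted complexity is subexponential

Fix, in this order,
$$\sigma=\frac1{4C_1},\qquad b=\frac{\lambda}{32}e^{-2/\sigma}.$$
Take $u$ and $\psi_*$ from Lemma 4, with $a=b\sigma$ and $\eta=b/4$. Set $W_0=1$. For $n\ge1$ we have
$$W_n:=e^{-bn}Z_n[u]\le Ce^{(P-b/2)n}.\tag{7}$$

Define
$$\ell_j=b^{-1}\log u(\psi_j)\ge\sigma\log(1/\psi_j),\qquad h_n=\max_{-1\le m\le n}\sum_{i=m+1}^n(\ell_i-1)\ge0.$$
At most $(n-j+1+h_n)/2$ indices in $[j,n]$ have $\ell_i\ge2$. The others have $\psi_i\ge e^{-2/\sigma}$. Hence
$$\pi_{jn}\le Ce^{-16b(n-j-h_n)}.\tag{8}$$

Call an orbit of length $n$ *regular* if $h_n=0$. Call it *biregular* if its time reversal is also regular. A regular orbit has $\ell_j\le n-j+1$, and in general $\psi_j\ge\psi_*e^{-2b\ell_j}$. So regular orbits satisfy
$$\psi_j\ge ce^{-2b(n-j)},\qquad R^-\le C+Cr^{-4}e^{-16bn}.\tag{9}$$
Biregular orbits also satisfy $\psi_j\ge ce^{-2bj}$, $\pi_{0j}\le Ce^{-16bj}$ and $R^+\le Cr^{-4}$.

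**Lemma 5 (disjointness).** *Let two chains of length $n$ have the same initial condition $(q_0,v_0)$. Suppose there are $s_1,\dots,s_n>0$ such that, for each chain and each $j\ge1$:*

- *$\psi_j\ge s_j$;*
- *the side $[q_{j-1},q_j]$ lies within $c_0s_j^2/4$ of a free segment.*

*Then the two chains have the same word.*

*Proof.* Suppose the words first differ at index $j$. Both chains leave $q_{j-1}$ along the same ray. One of them reflects at the nearer of the two scatterers. The other passes through that scatterer, and by (G) it reaches depth at least $c_0s_j^2/2$. This contradicts the second assumption. ∎

**Proposition 6.** *$P=0$.*

*Proof.* We first show that, uniformly in $n$,
$$\sum_w\ \sup_{x\text{ biregular}}\rho_{0n}(x)\le C.\tag{10}$$
For each word that has a biregular orbit, choose one, $x$. Since $\psi_0\ge c$, the leaf through its initial point is an atom $(Q,S)$ of a fixed size. So are the leaves $S+z\cdot q$ with $|z|\le\delta$, where $\delta$ is a small constant.

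Lemma 2 gives a chain for each such $z$ and each endpoint within $\delta$ of $q_n$. By Lemma 2(1) and (6), the initial conditions of these chains fill a subset of $M$ of measure at least $c\delta^{2D}\rho_{0n}(x)$.

Put $j^*=\min(j,n-j)$. These chains have $\psi_j\ge ce^{-2bj^*}$, and their $j$th vertex is within $C\delta e^{-14bj^*}$ of that of $x$. For small $\delta$, Lemma 5 shows that different words give disjoint subsets of $M$. This proves (10).

Now take any orbit, and let $m$ attain the maximum defining $h_n$. Orbits with $m=-1$ contribute at most $W_n$ to $Z_n[1]$.

If $m\ge0$, the part $[0,m]$ is regular. Choose $i\in[0,m]$ maximizing $\sum_{l<i}(\ell_l-1)$. Then the part $[i,m]$ is biregular, and $\psi_i,\psi_m\ge c$. Furthermore,
$$\prod_{l\le i}u(\psi_l)\ge e^{bi},\qquad\prod_{l\ge m}u(\psi_l)\ge e^{b(n-m)}.$$
Cut at $i$ and $m$, omitting parts of length zero. By (6), (7) and (10),
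$$Z_n[1]\le W_n+C\sum_{0\le i\le m\le n}W_iW_{n-m}\le Cn^2\max\{1,e^{(P-b/2)n}\}.$$
So $P\le\max\{0,P-b/2\}$, which forces $P=0$. ∎

### 3.3. Growth of atoms

**Proposition 7.** *There is $\alpha\in(0,1)$ with the following property. For every $r$-atom $\nu$, almost every point has an infinite forward orbit. For orbits of length $n\ge1$,*
$$\int(\tilde R^-)^\alpha d\nu\le C(1+r^{-A}\theta^n),\qquad\int(\tilde R^+)^\alpha d\nu\le Cr^{-A},\qquad\int\pi_{0n}^\alpha\,d\nu\le Cr^{-A}\theta^n.$$

*Proof.* Write $\Xi_n=1+r^{-A}\theta^n$. In this proof, suprema are over orbits starting on $\nu$.

*Step 1.* We claim that
$$\sum_w\sup f_ne^{bh_n}\le C\,\Xi_n.\tag{11}$$
This is immediate for $n=0$. Let $m_0=\lceil b^{-1}\log(1/r)\rceil$. By (9), regular orbits of length $m\ge m_0$ have $R^-\le C$.

Apply Lemma 2 to such an orbit, with $\varepsilon=0$ and a small constant $\delta$. The initial points of the resulting chains fill a subset of $2Q$ of volume at least $cr^Df_m$. As in the proof of (10), Lemma 5 shows that these sets are disjoint for different words. Thus
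$$\sum_w\ \sup_{x\text{ regular}}f_m\le C\qquad(m\ge m_0).$$

For a general orbit, let $m$ attain the maximum defining $h_n$. By (6), (7) and Proposition 6, the orbits with $m\ge m_0$ contribute at most $C\sum_mW_{n-m}\le C$ to (11). Those with $m<m_0$ contribute at most $Cr^{-2D}e^{bm_0}W_n\le Cr^{-A}\theta^n$. This proves (11).

The endpoint map is injective on each word, so (11) gives
$$\int e^{bh_n}d\nu\le C\,\Xi_n,\qquad \nu(\psi_n<s)\le Cs^c\,\Xi_n.\tag{12}$$

*Step 2: clearances.* Fix a word of length $n\ge0$, and consider the outgoing rays at the endpoints $q$ of its orbits. By (2), the map $(q,t)\mapsto q+tv(q)$, $t>0$, is injective. The front is convex, so the Jacobian of this map is at least $\psi_n$.

A ray passing within $s$ of a scatterer, without entering it, spends length at least $c\sqrt s$ in its outer $2s$-shell. That shell has volume at most $Cs$. If $\psi_n\ge s'$, then by Lemma 1 at most $C(s')^{-2d^2}$ scatterers are within reach. So the endpoints with $\psi_n\ge s'$ whose next flight has clearance less than $s$ have area at most $C(s')^{-2d^2-1}\sqrt s$.

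Take $s'$ to be a small power of $s$. By (11) and (12),
$$\nu(\text{the $n$th flight has clearance}<s)\le Cs^c\,\Xi_n.$$
In particular, tangencies have measure zero. Infinite flights also have measure zero, by Lemma 1 and because $q\mapsto v(q)$ is a local diffeomorphism.

*Step 3.* We also have $\nu(\operatorname{dist}(q_0,\partial Q)<s)\le Cs/r$. For small $\alpha$, Step 2, (8) and (12) therefore give
$$\int\tilde\omega_j^{-8\alpha}d\nu\le C\,\Xi_j,\qquad\int\pi_{ij}^{2\alpha}d\nu\le C\theta^{j-i}\,\Xi_j.$$
Apply the inequality $(\sum a_j)^\alpha\le\sum a_j^\alpha$ and Cauchy–Schwarz, and sum the geometric series. ∎

## 4. Exponential mixing

Put $\zeta=\alpha/8$. For a bounded Borel function $g$ on $M$ and $z\in\{\zeta,2\zeta\}$, define
$$\|g\|_z=\sup\{r^z|\nu(g)|:\ \nu\text{ an atom},\ r\text{ its size}\}.$$

### 4.1. Cells

Fix an atom $\nu$ and a time $n\ge1$. Put $\mathsf r(x)=c\tilde R^-(x)^{-2}$, with $c$ small. Let $Q'$ be a dyadic cube containing $q_n(x)$, of side $r'\le\mathsf r(x)$.

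By Lemma 2 and (2), the endpoints of the orbits with the same word as $x$ cover $2Q'$. The pair $(Q',S_n)$ is an $r'$-atom, and $|\nabla\log f_n|\le(r')^{-1/2}$ on it. These properties pass to dyadic subcubes.

For such a cube or subcube, call the set $\mathcal C$ of initial points with that word and with endpoint in the cube a *cell*. Denote the corresponding atom by $\nu_{\mathcal C}$ and its size by $r_{\mathcal C}$. Cells are nested or disjoint. The maximal cells partition $Q$ modulo a null set, and the one containing $x$ has size at least $\mathsf r(x)/2$.

For each cell,
$$\Big|\int_{\mathcal C}g\circ T^nd\nu-\nu(\mathcal C)\,\nu_{\mathcal C}(g)\Big|\le C\nu(\mathcal C)\,r_{\mathcal C}^{1/2-z}\|g\|_z.\tag{13}$$
To see this, divide $f_n$ by its mean and expand it in dyadic martingale differences. The $k$th difference is $O(2^{-k}r_{\mathcal C}^{1/2})$ and is constant on atoms of size $2^{-k}r_{\mathcal C}$. Summing over $k$ gives (13).

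Sum (13) over the maximal cells and use Proposition 7. For a large constant $K$, every $r$-atom satisfies
$$|\nu(g\circ T^n)|\le C\|g\|_z\qquad\text{for }n\ge K\log(1/r).\tag{14}$$
The proof also allows a different function $g$ for each word, with a common bound on $\|g\|_z$.

### 4.2. Matching

Call two $r$-atoms over the same cube *twins* if $\|\nabla S-\nabla S'\|_{C^1}\le r^{K_1}$. The constant $K_1$ is fixed below. Let $[g]_r$ be the supremum of $|\nu(g)-\nu'(g)|$ over twins of size $r$.

**Lemma 8.** *There are $K_1$, $K_2\ge K$ and $r_0>0$ such that the following holds for $r\le r_0$ and $N\ge K_2\log(1/r)$. Under twins of size $r$, the laws of the word of length $N$ differ by at most $Cr^{4\zeta}$ in total variation. Moreover,*
$$[g\circ T^N]_r\le[g]_{r^2}+Cr^{2\zeta}\|g\|_\zeta.\tag{15}$$

*Proof.* Let $\nu,\nu'$ be twins. Call an orbit of length $N$ from $\nu$ *good* if
$$\tilde R^-\le r^{-1/2},\qquad\tilde R^+\le r^{2-K_1},\qquad\pi_{0N}\le r^{K_1+2}.$$
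Choose $K_1$ large and then $K_2$ large. By Proposition 7, the orbits that are not good have measure at most $Cr^{\alpha/2}=Cr^{4\zeta}$.

Apply Lemma 2 to a good orbit, with $\varepsilon=r^{K_1}$ and $\delta=Cr^2$. The quantity $E$, computed with $\tilde R^\pm$, is $O(r)$. So its word and the cube of side $r^2$ containing its endpoint define a cell $\mathcal C$ of $\nu$ and a cell $\mathcal C'$ of $\nu'$. We call these cells *matched*.

Matched cells have mass ratio $1+O(r)$. By Lemma 2(2), their atoms are at distance at most $Cr^{2K_1+1/2}\le(r^2)^{K_1}$, so they are twins of size $r^2$.

For each of $\nu$ and $\nu'$, take the partition into maximal cells, and subdivide every cell of size greater than $r^2$ into cells of size $r^2$. The matched cells belong to these partitions. In each partition, the union $U$ of the unmatched cells has mass at most $Cr^{4\zeta}$. This proves the first assertion.

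By (13), the matched cells contribute at most $[g]_{r^2}+Cr^{1-2\zeta}\|g\|_\zeta$ to $|(\nu-\nu')(g\circ T^N)|$. The unmatched cells of $\nu$ contribute at most
$$C\|g\|_\zeta\int_U\big(r^{-2\zeta}+(\tilde R^-)^{2\zeta}\big)d\nu\le Cr^{2\zeta}\|g\|_\zeta,$$
by Cauchy–Schwarz and Proposition 7. The same bound holds for $\nu'$. ∎

Decrease $r_0$ so that $r_0^{\zeta/2}\le1/2$. Let $\mathcal B$ be the set of bounded Borel functions $g$ such that
$$\mu(g)=0,\qquad\|g\|_\zeta\le1,\qquad[g]_r\le r^\zeta\ \text{ for all }r\le r_0.$$
The next lemma is the only use of (M) in the proof of Theorem A.

**Lemma 9.** *Given $\eta,r_1>0$, there is $N$ with the following property. If $g$ and $g\circ T^N$ both belong to $\mathcal B$, then $|\nu(g\circ T^N)|\le\eta$ for all atoms $\nu$ of size at least $r_1$.*

*Proof.* There are finitely many cubes above any given size. Over each of them, the admissible $\nabla S$ form a totally bounded set in $C^1$. By subdivision into twins, the maps $S\mapsto\nu(g)$, for $g\in\mathcal B$, are uniformly equicontinuous. This has two consequences.

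First, $\mathcal B$ is totally bounded for $\|\cdot\|_{2\zeta}$. Indeed, atoms of size less than $r$ contribute at most $r^\zeta$ to this norm, and Arzelà–Ascoli handles the others.

Second, there are finitely many probability measures $\bar\nu_i\ll\mu$ with the following properties. Each is a mixture of atoms of one fixed size $r_2$. Every atom of size at least $r_1$ is within $\eta/3$ of some $\bar\nu_i$, uniformly on $\mathcal B$. To construct them, take a finite net of atoms and subdivide each to a small size $r_2$. Then average over the twins $S+z\cdot q$ with $|z|\le r_2^{K_1}$.

Choose a finite net $\{g_l\}\subset\mathcal B$ for $\|\cdot\|_{2\zeta}$. If the net is fine enough, (14) shows that each $g\in\mathcal B$ has an index $l$ with $|\bar\nu_i((g-g_l)\circ T^N)|\le\eta/3$, for all $i$ and all $N\ge K\log(1/r_2)$. By mixing, $\bar\nu_i(g_l\circ T^N)\to0$ for each of the finitely many pairs $(i,l)$. Take $N$ large. ∎

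**Proposition 10.** *There is $\gamma>0$ with the following property. Let $G$ be a function of finitely many of $X_0,X_1,\dots$, with $|G|\le1$ and $\mu(G)=0$. Then $\|G\circ T^n\|_\zeta\le4e^{-\gamma n}$ for all $n\ge0$.*

*Proof.* Put $g_n=G\circ T^n$ and $N_r=\lceil K_2\log(1/r)\rceil$. Take $\gamma$ small enough that $e^{\gamma N_r}\le r^{-\zeta/2}$ for all $r\le1/2$. We will decrease $\gamma$ once more; no other constant depends on it.

The first assertion of Lemma 8 gives $[g_n]_r\le Cr^{4\zeta}$ for every $n$ and every $r\le r_0$. So for fixed $n_0$, the following numbers are finite:
$$\mathsf A=\max_{n\le n_0}e^{\gamma n}\|g_n\|_\zeta,\qquad\mathsf B=\sup_{n\le n_0,\ r\le r_0}e^{\gamma n}r^{-\zeta}[g_n]_r.$$

In $\mathsf B$, the terms with $n\le N_r$ are bounded by $C$. By (15) with $N=N_r$, the other terms are at most $r^{\zeta/2}(\mathsf B+C\mathsf A)$. Hence
$$\max(\mathsf A,\mathsf B)\le C_2(1+\mathsf A).$$

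We now bound $\mathsf A$. Consider $e^{\gamma n}r^\zeta|\nu(g_n)|$ for an $r$-atom $\nu$ and $n\le n_0$. If $n\le N_r$, it is at most $1$. If $n>N_r$, it is at most $Cr^{\zeta/2}\mathsf A$ by (14). Choose $r_1$ so that this is at most $\mathsf A/2$ for $r<r_1$.

For $r\ge r_1$, take $N$ from Lemma 9 with $\eta=1/(4C_2)$. Decrease $\gamma$ so that $e^{\gamma N}\le2$. The terms with $n\le N$ are then at most $2$. For $N<n\le n_0$, put
$$g=\frac{e^{\gamma(n-N)}g_{n-N}}{C_2(1+\mathsf A)}.$$
Both $g$ and $g\circ T^N$ belong to $\mathcal B$, so Lemma 9 gives $e^{\gamma n}|\nu(g_n)|\le(1+\mathsf A)/2$.

Altogether $\mathsf A\le2+\mathsf A/2$. Thus $\mathsf A\le4$ for every $n_0$. ∎

### 4.3. Proof of Theorem A

For each word $w$ of length $k$, let $[w]\subset M$ be its cylinder and let $G_w$ be a function as in Proposition 10. To bound $\beta(n)$, it suffices to show that, uniformly in $k$ and the $G_w$,
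$$\Big|\sum_w\int_{[w]}G_w\circ T^{k+n}d\mu\Big|\le C\theta^n.$$
Use (D). The atoms of size less than $e^{-n/(2K)}$ have exponentially small total weight. To each of the others, apply (14) at time $k+\lceil n/2\rceil$, with the functions $G_w\circ T^{\lfloor n/2\rfloor}$. Proposition 10 gives the bound.

For Hölder functions, consider two orbits with the same scatterers at times $-k,\dots,k$. By (2),
$$\mathsf m_{j+1}^--\mathsf m_j^-\ge c(\psi_j|\Delta q_j|^2+|\Delta v_j|^2)\ge c\psi_j|\mathsf m_j^+|.$$
So once $\mathsf m_j^-$ is positive, it grows by a factor $1+c\psi_j$ at each step. Since $|\mathsf m_j^\pm|\le C$, we get $\mathsf m_1^-\le C\pi_{0k}$, provided $\lambda$ was chosen small. Time reversal gives $\mathsf m_{-1}^+\ge-C\pi_{-k,0}$. Hence
$$\psi_0|\Delta q_0|^2+|\Delta v_0|^2\le C(\pi_{-k,0}+\pi_{0k}).$$

By (D) and Proposition 7, the right side is exponentially small outside a set of exponentially small measure. So a Hölder function is within $C\theta^k$ in $L^1$ of its conditional expectation given $X_{-k},\dots,X_{k-1}$. Here $C$ and $\theta$ also depend on its Hölder norm and exponent. Take $k=\lfloor n/3\rfloor$ and use the bound on $\beta$. ∎

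## 5. The distribution of long flights

Put $\chi=1/(16d+1)$. For large $t$, let $s=t^{-32\chi}$. Then
$$ts^{d/2}=t^\chi,\qquad s^{d+1/8}=t^{-2-2\chi}.$$

**Lemma 11.** *There is a set of directions $V_t\subset S^{d-1}$ with $|V_t|\le Ct^{-1-\chi}$ and the following property. Take a free segment of length $t$ and direction $v\notin V_t$, and let $k\in\mathcal K$ be given by Lemma 1. For every point $z$ of the segment and every scatterer $O$, the number $k\cdot z$ is either outside the interval $k\cdot O$ or within $Cs$ of one of its ends.*

*Proof.* Suppose the conclusion fails for $z$ and $O$, with a large constant. On a subsegment of length $st$ containing $z$, the level $k\cdot z$ varies by $O(s)$. The scatterer $O$ contains the convex hull of the two inscribed balls at its extreme levels. So it contains a cylinder parallel to $k$, of radius $c\sqrt s$, spanning all levels of the subsegment.

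Project the subsegment onto $k^\perp$. The $c\sqrt s$-neighbourhood of the projection misses a translate of $\mathcal L\cap k^\perp$. By the flatness theorem, some nonzero $k'\in k^\perp$ in the dual of this lattice satisfies
$$\sqrt s\,|k'|+st\,|k'\cdot v|\le C.$$

Let $V_t$ be the set of directions that satisfy such a condition together with $|k\cdot v|\le C/t$. For $d=2$, it is empty when $t$ is large. For $d\ge3$,
$$|V_t|\le\frac Ct\sum_{0<|k'|\le C/\sqrt s}\frac1{st|k'|}\le\frac{C}{t^2s^{d/2}}=Ct^{-1-\chi}.\qquad∎$$

The first part of the next proposition is a quantitative form of results in [NSV]. The second part shows that long flights do not cluster.

**Proposition 12.** *Assume (M).*

1. *We have $\mu(|\kappa_0|>t)\le Ct^{-2}$, and*
$$\int_{|\kappa_0|\le t}\kappa_0\otimes\kappa_0\,d\mu=2\bar\tau\,\Sigma\log t+O(1).$$
*If there is no free slab, then $\mu(|\kappa_0|>t)\le Ct^{-2-\chi}$.*
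2. *For all $j\ge1$, $\ \mu(|\kappa_0|>t,\ |\kappa_j|>t)\le Ct^{-2-\chi}$.*

*Proof of 1.* Let $\hat\mu$ be normalized Liouville measure for the flow. Let $F_t$ be the event that there is no collision during $[0,t]$. For every bounded function $\phi$ of the velocity,
$$\int_{F_t}\phi(v)\,d\hat\mu=\bar\tau^{-1}\int(\tau_0-t)_+\,\phi(v_0)\,d\mu.\tag{16}$$
The case $t=0$ and Markov's inequality give $\mu(\tau_0\ge t,\ v_0\in V)\le C|V|/t$ for every set of directions $V$. With Lemma 1, this gives $\mu(\tau_0\ge t)\le Ct^{-2}$.

By Lemma 11, a free segment with $v\notin V_t$ stays within $Cs$ of a free slab, or of one of finitely many hyperplanes modulo $\mathcal L$. These hyperplanes correspond to levels where two intervals $k\cdot O$ touch. We treat them as slabs of width zero.

For a free slab of width $w$ and unit normal $e=k/|k|$, the trajectories staying in it for time $t$ contribute
$$\frac{|k|}{(1-\varphi)|S^{d-1}|}\int_{S^{d-1}}(w-t|v\cdot e|)_+\,\phi(v)\,dv$$
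to the left side of (16). Widening a slab by $Cs$ adds measure $O(s/t)$. The events for nonparallel slabs overlap in measure $O(t^{-2})$. Also $\int_{\mathbb R}(w-t|a|)_+\,da=w^2/t$, and the integral of $v\otimes v$ over the unit sphere of $e^\perp$ is $|B^{d-1}|(I-e\otimes e)$. Hence
$$\int_{F_t}v\otimes v\,d\hat\mu=\Sigma/t+O(t^{-1-\chi}).$$

If $\Sigma=0$, the improved tail bound follows from (16). In general, integrate (16) over $[0,t]$ with $\phi=v\otimes v$. Since $t\int_{\tau_0>t}\tau_0\,d\mu=O(1)$ and $\kappa_0=\tau_0v_0+O(1)$, this gives the covariance formula.

*Proof of 2.* For $j\ge C_3\log t$, with $C_3$ large, use Theorem A and part 1. For smaller $j$, it suffices to bound $\mu(\tau_0\ge t,\ \tau_j\ge t)$. Put $n=j+1$. Discard the orbits with $v_0$ or $v_j$ in $V_t$; they have measure at most $Ct^{-2-\chi}$.

Apply Lemma 11 at the ends of the two flights. The points $q_0,q_1,q_n$ lie in caps of depth $Cs$ in the directions $\pm k$, $k\in\mathcal K$. These caps have total area at most $Cs^{D/2}$. On each cap the normal is within $C\sqrt s$ of $\pm k/|k|$, so $\psi_0,\psi_1,\psi_n\le C\sqrt s$.

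Use the density $\rho_{0n}\,dq_0\,dq_n$. The remaining orbits have measure at most
$$Cs^D\,s^{9/8}\sum_w\sup\rho_{0n}\,(\psi_0\psi_1\psi_n)^{-3/4}\le C_\eta\,s^{d+1/8}e^{\eta n}.$$
The last step is Lemma 4 with $a=0$, together with $P=0$. Choose $\eta=\chi/C_3$. ∎

## 6. Limit theorems

By time reversal, $\kappa_0$ is symmetric. All its truncations by modulus are therefore centred.

### 6.1. No free slab

Here $\kappa_0\in L^p$ for some $p>2$. Gouëzel's theorem [Go, Theorem 1.2] applies to any centred stationary process in $L^p$, $p>2$, that is exponentially strongly mixing. It gives an almost sure approximation by Brownian motion with error $O(n^{1/2-c})$.

Suppose the limiting variance vanishes in a direction $e\ne0$. The covariances decay exponentially, so the variances of the partial sums of $e\cdot\kappa_j$ are bounded. Thus $e\cdot\kappa_0=U\circ T-U$ for some $U\in L^2$.

By the ergodic theorem, $U$ is measurable with respect to $(X_j)_{j\ge0}$, and also with respect to $(X_j)_{j<0}$. By Theorem A, for large $n$ the pair $(U,U\circ T^n)$ is close in total variation to an independent pair. The difference $U\circ T^n-U$ takes countably many values. Hence $U$ is constant on some set $E$ of positive measure, which we may take on a single scatterer modulo $\mathcal L$.

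All returns to $E$ have displacement in $\mathcal L\cap e^\perp$. This group lies in a proper sublattice $\mathcal L'$ of finite index. In the billiard on $\mathbb R^d/\mathcal L'$, almost no orbit connects different lifts of $E$. This contradicts (M), so the Brownian motion is nondegenerate.

### 6.2. Free slabs: approximation by a random walk

We use Berbee's lemma [Be]. A random vector whose $\beta$-coefficient with respect to a given collection of variables is $\beta$ can be replaced by a copy independent of them, equal to the original with probability $1-\beta$.

Divide each *stage* $[2^m,2^{m+1})$ into alternating *gaps* of length $m^2$ and *blocks* of length $m^8$. Begin with a gap; the last piece may be shorter. By Berbee's lemma, Theorem A and Borel–Cantelli, we may treat the blocks as independent, at the cost of changing finitely many terms. Separately, we may do the same for the gaps within each stage.

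Put $L=m^{34/\chi}$. The *record* of a block is the position and value of the entry whose modulus exceeds $L$ and all other moduli in the block. The record is empty if there is no such entry.

Independently for each block, construct independent copies $Y_j$ of $\kappa_0$ so that the records of $\kappa$ and $Y$ are maximally coupled. In the gaps, choose the $Y_j$ independently of everything else.

It suffices to show that the partial sums of $\kappa_j-Y_j$ within stage $m$ are $O(2^{m/2}\log^2m)$, outside an event of probability $O(m^{-2})$. We use the following consequence of the inequalities of Kolmogorov and Chebyshev.

**(K)** Suppose centred variables form independent consecutive groups, and let $\Delta_I$ be the sum of the moduli in group $I$. If $\sum_I\mathbb E\Delta_I^2\le C2^mm^{-2}$, then all partial sums are at most $2\cdot2^{m/2}$, outside an event of probability $O(m^{-2})$.

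*Gaps.* The gaps contain $O(2^mm^{-6})$ indices. So with probability $1-O(m^{-6})$, no entry of either process in a gap exceeds $2^{m/2}$. After truncation at that level, each gap has $\mathbb E\Delta_I^2\le Cm^5$. There are $O(2^mm^{-8})$ gaps, so (K) applies to each process.

*Large entries in blocks.* For either process and $|z|>L$, the probability that the record is $(j,z)$ equals $\mu(\kappa_0=z)$ minus a nonnegative defect. By Proposition 12, for $t\ge L$ the defects summed over $j$ and $|z|>t$ are at most $Cm^{16}t^{-2-\chi}$.

So the same bound holds for the probability that the two records differ and one of them exceeds $t$. It also holds for the probability that an entry other than the record exceeds $t$. Therefore
$$\mathbb E\Big(\sum_{j\in I}\big|\kappa_j1_{|\kappa_j|>L}-Y_j1_{|Y_j|>L}\big|\Big)^2\le Cm^{32}L^{-\chi}=Cm^{-2},$$
and (K) applies.

*Small entries in blocks.* Truncate either process at $L$. Its covariance at lag $k$ is at most $C\min(\log L,\,L^2\theta^k)$. So the block sums have total variance at most $C2^m\log^2m$. They are independent and centred, and all partial sums inside a block are bounded by $m^8L$. By Bernstein's maximal inequality, the partial sums exceed $2^{m/2}\log^2m$ with probability at most $Ce^{-c\log^2m}$.

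Borel–Cantelli now gives the approximation in Theorem C.

### 6.3. The law of the iterated logarithm

We use Einmahl's theorem [Ei, Corollary 2.4], which extends [EL]. Let $Y_j$ be independent, identically distributed and centred, and put $\mathsf H(t)=\|\mathbb E[Y_0\otimes Y_0;\,|Y_0|\le t]\|$. Suppose that eventually $c_n/\sqrt n$ increases to infinity and $c_n/n$ decreases, and that $\sum_n\mathbb P(|Y_0|\ge c_n)<\infty$. Then, almost surely,
$$\limsup_n\frac{|\sum_{j<n}Y_j|}{c_n}=\sup\Big\{a\ge0:\ \sum_n\frac1n\exp\Big(-\frac{a^2c_n^2}{2n\mathsf H(c_n)}\Big)=\infty\Big\}.$$

Our sequence $c_n$, taken from [EL, BTe], has the required monotonicity. Also $\sum c_n^{-2}<\infty$, because $\int_0^\infty(1+e^z\sin^2z)^{-1}dz<\infty$.

By Proposition 12, $\mathsf H(c_n)\sim\bar\tau\|\Sigma\|\log n$. With $y=\log\log n$, the series above behaves like
$$\int^\infty\exp\big(y-(a^2+o(1))\,y\,(1+y\sin^2\log y)\big)\,dy.$$
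This converges for $a>1$. It diverges for $a<1$, as the unit intervals around the points $y=e^{k\pi}$ show. The error in §6.2 is $o(c_n)$, so Theorem C follows. ∎

### 6.4. Proof of Theorem B

If there is no free slab, §6.1 gives the invariance principle for $q_n$ under $\mu$, with a nondegenerate limit.

If there is a free slab, truncate $Y_0,\dots,Y_{n-1}$ at $\sqrt n(\log n)^{1/4}$. By Proposition 12, this changes nothing with probability tending to one, and each truncated variable has covariance $(\bar\tau\Sigma+o(1))\log n$. Lindeberg's invariance principle and §6.2 show that $q_{\lfloor nt\rfloor}/\sqrt{n\log n}$ converges to Brownian motion with covariance $\bar\tau\Sigma$.

Since $T$ is ergodic, these functional limit theorems hold under every probability measure absolutely continuous with respect to $\mu$ [Zw]. An absolutely continuous initial law for the flow gives such a measure at the first collision.

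Finally, the number of collisions up to time $t$ is almost surely $t/\bar\tau+o(t)$, and $q(t)$ lies on the segment between consecutive collision points. A time change gives the limits for the flow, with the covariance divided by $\bar\tau$. ∎
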